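\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title[Explicit $\Lambda(p)$ sets]{Explicit $\Lambda(p)$ sets of nearly maximal size, uncertainty principles, and exact signal recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>2$, and let $S\subset\{0,\dots,N-1\}$ be a set such that
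$$\|f\|_p\le C\|f\|_2$$
for every trigonometric polynomial $f$ with frequencies in $S$. Then $|S|=O(N^{2/p})$, and Bourgain proved that random sets attain this bound. The classical explicit examples attain it only when $p$ is an even integer, and have $O(N^{1/2})$ elements. For every $p>2$ and $\epsilon>0$ we construct such sets deterministically, with $|S|\ge N^{2/p-\epsilon}$ and with $C$ independent of $N$. Each element is computable in time polynomial in $\log N$.

We then obtain explicit sets of $N^{d(1-\epsilon)}$ frequencies in $\Z_N^d$ whose loss does not prevent the exact recovery of any signal supported on a small fixed proportion of the group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about constructing large sets of frequencies that satisfy the restriction estimates and uncertainty principles known for random sets. Donoho and Stark \cite{DS} showed that an uncertainty principle allows a sparse signal to be recovered when some of its frequencies are missing. Iosevich and Mayeli \cite{IM} showed that a restriction estimate for the missing set improves the conclusion, and asked which sets satisfy one. The strongest general answer is Bourgain's $\Lambda(p)$ theorem \cite{B89}. It applies to most sets of the appropriate size, but gives no efficient way to find one with certainty.

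Our main result, Theorem \ref{main}, is a deterministic version of Bourgain's theorem for the trigonometric system. It covers every $p>2$, has a bounded constant, and loses an arbitrarily small power of $N$ in the size of the set. The sets are built on a tree. We show that functions whose frequencies lie on sufficiently many different branches cannot all be large at once, and then convert this multilinear estimate to a linear one.

Section \ref{prelim} contains notation and earlier work. In Section \ref{results} we state the main theorem, derive an uncertainty principle, and describe the construction. Section \ref{recovery} gives the application to signal recovery. The remaining proofs are in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Rudin, Bourgain, and $\Lambda(p)$ sets}
All $L^p$ norms on a compact abelian group are taken with respect to Haar probability measure. Throughout, $p>2$ and
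$$\gamma=\frac12-\frac1p.$$
For a set $S$ of characters, $K_p(S)$ is the least constant such that $\|f\|_p\le K_p(S)\|f\|_2$ for all polynomials $f$ with spectrum in $S$. An infinite set is a \emph{$\Lambda(p)$ set} if this constant is finite. By duality, $K_p(S)$ is also the best constant in the restriction estimate
$$\Big(\sum_{\xi\in S}|\widehat f(\xi)|^2\Big)^{1/2}\le K_p(S)\|f\|_{p'}.$$
It is invariant under translations and automorphisms, and Minkowski's inequality gives
\begin{equation}\label{product}
K_p(S\times S')\le K_p(S)K_p(S').
\end{equation}

Rudin \cite{R} proved that $|S|\le C_pK_p(S)^2N^{2/p}$ for $S\subset\{0,\dots,N-1\}$. This is sharp, by the following special case of Bourgain's theorem.

\begin{theorem}[\cite{B89}]\label{bourgain}
Every set of $N$ characters contains a subset $S$ with $|S|\ge N^{2/p}$ and $K_p(S)\le C_p$.
\end{theorem}

Other proofs are due to Talagrand \cite{T} and to Burstein, Iosevich and Krause \cite{BIK}. All three choose $S$ at random. See \cite{B01} for a survey.

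\subsection{Explicit examples}

\begin{definition}
A family of sets $S_N\subset\{0,\dots,N-1\}$ is \emph{explicit} if there are deterministic algorithms, running in time $(\log N)^{O(1)}$, which compute $|S_N|$, compute the $i$-th element of $S_N$ in a fixed enumeration, and decide membership in $S_N$.
\end{definition}

When $p=2h$ is even, $\|f\|_p^p$ can be expanded, and sets with few representations of each $h$-fold sum give explicit examples of size comparable to $N^{1/h}$ \cite{R}. The additive energy criterion in \cite{IM} is of this type, with $h=2$. For general $p$, rounding up gives size $N^{1/\lceil p/2\rceil}$. To our knowledge, this was the best exponent available for an explicit family with bounded $K_p$. In particular, we know of no earlier explicit family of size $N^{0.51}$ with $K_p$ bounded for any $p>2$.

More is known if the constant may grow like $N^{o(1)}$. Decoupling gives such bounds for discrete paraboloids \cite{BD}. One can also take the integers whose $J$ digits all lie in a small set supplied by Theorem \ref{bourgain}, in the spirit of the Cantor sets of {\L}aba and Wang \cite{LW}. Such a set, however, contains the spectrum of a product of $J$ binomials, and its constant grows exponentially in $J$. The difficulty is to keep the constant bounded, and a bounded constant is what gives recovery of signals of positive density. Finally, explicit almost Euclidean subspaces of $\ell_1^N$ of dimension $N^{1-o(1)}$ are known \cite{I}, but they are not spanned by characters.

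\section{Explicit $\Lambda(p)$ sets and uncertainty principles in $\Z_N^d$}\label{results}

\subsection{The main theorem}

\begin{theorem}[Explicit $\Lambda(p)$ sets]\label{main}
For every $p>2$ and $\epsilon>0$ there are a constant $C$ and an explicit family $S_N\subset\{0,\dots,N-1\}$ such that, for all $N$,
$$|S_N|\ge N^{2/p-\epsilon}\qquad\text{and}\qquad K_p(S_N)\le C.$$
The bound holds whether $S_N$ is regarded as a subset of $\Z$ or of $\Z_N$.
\end{theorem}

\begin{remark}
By Rudin's bound, $2/p$ cannot be replaced by a larger number. We do not reach $\epsilon=0$: both $C$ and the exponent in the running time depend on $p$ and $\epsilon$. The proof uses Theorem \ref{bourgain} once, in a group of order $(\log\log\log N)^{O(1)}$, where exhaustive search is affordable.
\end{remark}

\begin{remark}
By the Littlewood--Paley inequality, $\Lambda=\bigcup_{j\ge0}(2^j+S_{2^j})$ is an infinite $\Lambda(p)$ set. It has at least $cN^{2/p-\epsilon}$ elements in $[1,N]$ for every $N$, and membership in it is decidable in polynomial time.
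\end{remark}

\begin{corollary}[Uncertainty principle]\label{UP}
For every $d\ge1$ and $0<\epsilon<1$ there are a constant $C$ and explicit sets $\Sigma_N\subset\Z_N^d$ with $|\Sigma_N|\ge N^{d(1-\epsilon)}$ such that the following holds. If $\widehat f$ is supported in $\Sigma_N$, then $\|f\|_2\le C\|f\|_1$, and for every $E\subset\Z_N^d$,
$$\|f1_E\|_2\le C\Big(\frac{|E|}{N^d}\Big)^{\epsilon/4}\|f\|_2 .$$
In particular, $|\operatorname{supp}f|\ge C^{-4/\epsilon}N^d$ unless $f=0$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $2/p=1-\epsilon/2$ and with $\epsilon/2$ in place of $\epsilon$. Put $\Sigma_N=S_N^d$. By \eqref{product}, $K_p(\Sigma_N)$ is bounded. H\"older's inequality gives $\|f1_E\|_2\le(|E|/N^d)^\gamma\|f\|_p$ and $\|f\|_2\le K_p(\Sigma_N)^{p/(p-2)}\|f\|_1$.
\end{proof}

\subsection{The construction over a finite field}\label{construction}
Fix an integer $P\ge1$ and a positive rational $\beta\ne1$ with $p<2(1+\beta)$. For $\eta>0$ put
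\begin{equation}\label{theta}
\begin{aligned}
\theta&=1-\beta+\eta,&\quad p_1&=2(2-\theta)/(1+\eta)&&\text{if }\beta<1,\\
\theta&=1/\beta+\eta,&\quad p_1&=2(1+1/\theta)&&\text{if }\beta>1.
\end{aligned}
\end{equation}
In both cases $p_1\to2(1+\beta)$ as $\eta\to0$. Fix a rational $\eta$ so small that $\theta<1$ and $p_1>p$, and put
$$k=\lceil2/\eta^2\rceil,\qquad t=\lceil16Pk/\eta\rceil,\qquad\kappa=2^{k\lceil1/\eta\rceil}.$$
Then fix integers $r>t+2$ and $s=\beta r$, and put $B=(r+1)(t+1)+1$. We call these numbers the \emph{fixed parameters}. Note that $t$ does not depend on $r$.

The quantities that grow are a prime $q$ and an integer $m$. Write $\F=\F_q$, $\chi(u)=e^{2\pi iu/q}$ and $J=mP$. A word $x=(x_1,\dots,x_J)$ consists of $J$ \emph{digits} $x_j\in\F^r$. We group the digits into $m$ \emph{letters}
$$X_a=(x_j)_{a(j)=a}\in\F^{Pr},\qquad\text{where }a(j)=\lceil j/P\rceil .$$
The construction uses a digit set $D\subset\F^r$, a map $\psi:D\to\F^s$, and a \emph{table} of $s\times r$ matrices
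$$L_{a,i}(X),\qquad 1\le a\le m,\quad 1\le i\le J+m,\quad X\in\F^{Pr}.$$
Set $M_{a,j}=L_{a,j}$ if $\beta<1$, and $M_{a,j}=L_{a,a+j}$ if $\beta>1$. To each $x\in D^J$ we attach the linear form
\begin{equation}\label{phase}
\Theta_x(y,b)=\sum_{j=1}^J\Big(x_j\cdot y_j+\psi(x_j)\cdot b_{a(j)+j}+\sum_{a<a(j)}\big(M_{a,j}(X_a)x_j\big)\cdot b_{a+j}\Big)
\end{equation}
in the variables $y_1,\dots,y_J\in\F^r$ and $b_1,\dots,b_{J+m}\in\F^s$. Our set is
\begin{equation}\label{defS}
S=\{\Theta_x:x\in D^J\}\subset\F^n,\qquad n=m\big(Pr+(P+1)s\big),\qquad |S|=|D|^{mP}.
\end{equation}

The last sum in \eqref{phase} makes every letter act on every later digit. Since it is indexed by $a+j$, as in a product of two polynomials, all these actions share only $J+m$ auxiliary variables. This is why $S$ is large.

We need the table to satisfy one condition. For an $s\times r$ matrix $\Delta$ and a subspace $U\subset\F^{\max(r,s)}$, define a subspace of $\F^r$ by
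$$\Delta[U]=U\cap\ker\Delta\quad\text{if }\beta<1,\qquad\Delta[U]=\Delta^{-1}(U)\quad\text{if }\beta>1.$$

\begin{definition}\label{generic}
A \emph{configuration} is a list of triples $(a_l,Z_l,Z_l')$, $1\le l\le k$, with $1\le a_l\le m$ and $Z_l,Z_l'\in\F^{Pr}$, such that the pairs $(a_l,Z_l)$ are distinct from each other and from all the pairs $(a_{l'},Z'_{l'})$. Given a configuration, put
$$\Delta_{l,i}=L_{a_l,i}(Z_l)-L_{a_l,i}(Z_l'),\qquad e_i(U)=\sum_{l=1}^k\dim\Delta_{l,i}[U].$$
Call $U$ \emph{exceptional at $i$} if $e_i(U)\ge k\theta\dim U$; this includes $U=0$. The table is \emph{generic} if $\sum_ie_i(U_i)<t$ for every configuration and every choice of subspaces $U_i$ exceptional at $i$.
\end{definition}

This is a variant of the subspace designs of Guruswami and Xing \cite{GX}. It can be checked by linear algebra.

\begin{proposition}\label{ingredients}
Let $q$ be large in terms of the fixed parameters, and let $J+m\le q$. Given $T\subset\F^{r+s}$ with $|T|\ge q^r$, one can find deterministically, in time $q^{O(1)}$,
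\begin{itemize}
\item[i)] a generic table;
\item[ii)] a set $D\subset\F^r$ with $|D|\ge q^{r-t-2}$ that has fewer than $B$ points in every affine subspace of dimension $t$;
\item[iii)] a map $\psi:D\to\F^s$ with $K_p(\operatorname{graph}\psi)\le K_p(T)$.
\end{itemize}
\end{proposition}

\begin{theorem}\label{core}
Suppose that \textup{i)} and \textup{ii)} hold, and that $K_p(\operatorname{graph}\psi)\le K_1$. Then the set \eqref{defS} satisfies $K_p(S)\le C$, where $C$ depends only on $p$, $K_1$ and the fixed parameters.
\end{theorem}

\subsection{A multilinear estimate}
A \emph{node of depth $a$} is a sequence $\nu=(X_1,\dots,X_a)$ of letters from $D^P$. The nodes form a rooted tree whose leaves are the words in $D^J$. Two nodes are \emph{incomparable} if neither extends the other. For $f=\sum_xc_x\chi(\Theta_x)$, let $f_\nu$ be the part of the sum over the words that extend $\nu$. We call $\|f_\nu\|_2^2$ the \emph{mass} of $\nu$, and say that $f$ \emph{lives below $\nu$} if $f=f_\nu$.

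\begin{theorem}\label{multilinear}
Suppose that \textup{i)} and \textup{ii)} hold. Let $g_1,\dots,g_\kappa$ live below pairwise incomparable nodes, with $\|g_l\|_2\le1$. Then
$$\big\|\min_l|g_l|\big\|_p\le C,$$
where $C$ depends only on $p$ and the fixed parameters.
\end{theorem}

\begin{remark}
This is an analogue of the multilinear restriction estimate of Bennett, Carbery and Tao \cite{BCT}. Two features matter here. There is no loss in the number of scales, and the constant does not depend on the depths at which the nodes separate. The passage to Theorem \ref{core} adapts the broad--narrow argument of Bourgain and Guth \cite{BG}, with pieces chosen by mass instead of diameter.
\end{remark}

\section{Signal recovery in $\Z_N^d$}\label{recovery}

\begin{corollary}[Exact recovery]\label{ER}
Let $\Sigma_N$ and $C$ be as in Corollary \ref{UP}. Suppose that $f:\Z_N^d\to\mathbb C$ is supported in a set $E$ with
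$$|E|<\frac{N^d}{4C^2}.$$
Then $f$ is the unique function of least $L^1$ norm whose Fourier transform agrees with $\widehat f$ outside $\Sigma_N$.
\end{corollary}

\begin{proof}
We use the standard argument from \cite{DS}. Any competitor is $f+g$, where $g\ne0$ has spectrum in $\Sigma_N$. Then
$$\|g1_E\|_1\le(|E|/N^d)^{1/2}\|g\|_2<\tfrac12\|g\|_1,$$
so $\|f+g\|_1\ge\|f\|_1+\|g\|_1-2\|g1_E\|_1>\|f\|_1$.
\end{proof}

\begin{remark}
With $N^{d(1-\epsilon)}$ missing frequencies, the Donoho--Stark condition allows supports of size $O(N^{d\epsilon})$. The restriction criterion of \cite{IM}, with any exponent between $1$ and $2$, allows at most $O(N^{2d\epsilon})$. Supports of positive density were known to be recoverable for random missing sets, by Bourgain's theorem; see \cite[Section 4.3]{BIK}. Corollary \ref{ER} gives this for specified sets, with no probability of failure.
\end{remark}

\section{Proof of Theorems}\label{proofs}

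\subsection{Entropy}
Let $z$ be a random vector over $\F$, and let $\cP$ be a finitely valued random variable. For a subspace $V$, let $z_V$ be the restriction to $V$ of the functional $v\mapsto v\cdot z$. With $H$ denoting Shannon entropy, put
$$\cD_V(z\mid\cP)=\dim V\log q-H(z_V\mid\cP).$$
We omit the subscript when $V$ is the whole space. As a function of $V$, this quantity vanishes at $0$, is nondecreasing, and is supermodular:
$$\cD_V+\cD_W\le\cD_{V\cap W}+\cD_{V+W}.$$
We also put
$$\cD_{V/U}(z\mid\cP)=\cD_{V+U}(z\mid\cP)-\cD_U(z\mid\cP)=\dim\frac{V+U}{U}\,\log q-H(z_V\mid z_U,\cP).$$
This is nonnegative, and does not decrease when information is added to $\cP$.

The next lemma is an entropy form of the Brascamp--Lieb inequality. The proof is the critical subspace induction of \cite{BCCT}.

\begin{lemma}\label{BL}
Let $\cD$ be a nondecreasing supermodular function on the subspaces of a finite vector space $\mathbb V$. Let $V_1,\dots,V_k$ be subspaces and $c_1,\dots,c_k\ge0$. If $U$ maximizes $\sum_lc_l\dim(V_l\cap U)-\dim U$, then
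$$\sum_lc_l(\cD_{V_l+U}-\cD_U)\le\cD_{\mathbb V}-\cD_U .$$
\end{lemma}

\begin{proof}
We induct on $\dim\mathbb V$. For $W\supset U$ we have
$$\dim\frac{(V_l+U)\cap W}{U}=\dim(V_l\cap W)-\dim(V_l\cap U).$$
So $0$ is a maximizer for the images of the $V_l$ in $\mathbb V/U$. If $U\ne0$, the claim follows by induction.

Suppose $U=0$. We may assume that $\cD_0=0$ and that every $V_l$ is nonzero. The vector $c$ lies in the compact polytope defined by $c_l\ge0$ and $\sum_lc_l\dim(V_l\cap W)\le\dim W$ for all $W$. The claim is linear in $c$, so we may take $c$ to be a vertex.

If the constraint is an equality for some $W\ne0,\mathbb V$, then $W$ is also a maximizer. The first case and the induction hypothesis give
$$\sum_lc_l(\cD_{V_l+W}-\cD_W)\le\cD_{\mathbb V}-\cD_W,\qquad\sum_lc_l\cD_{V_l\cap W}\le\cD_W.$$
Add these and use supermodularity. If there is no such $W$, the vertex has at most one nonzero coordinate $c_l$. Taking $W=V_l$ shows that $c_l\le1$, and monotonicity finishes the proof.
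\end{proof}

\subsection{The multilinear estimate}
The \emph{shear at a node} $(X_1^0,\dots,X_{a_0}^0)$ is the measure-preserving substitution
$$y_j\mapsto y_j-\sum_{a\le a_0,\ a<a(j)}M_{a,j}(X_a^0)^{\mathsf T}b_{a+j}.$$
Its effect on \eqref{phase} is to replace $M_{a,j}(X_a)$ by $M_{a,j}(X_a)-M_{a,j}(X_a^0)$ for each $a\le a_0$.

\begin{proof}[Proof of Theorem \ref{multilinear}]
\emph{Step 1: a reference branch.} Walk down from the root, always moving to a child whose subtree contains the largest number of the given nodes. The walk ends at one of them, say $\nu_0=(X_1^0,\dots,X^0_{a_0})$. At a step with $c$ occupied children, the number of remaining nodes is divided by at most $c\le2^{c-1}$, and $c-1$ occupied children are left behind. In all, at least $\log_2\kappa$ are left behind.

We can therefore select functions $f_0$ and $f_l$, $1\le l\le k\lceil1/\eta\rceil$, from the given ones, so that $f_0$ lives below $\nu_0$ and the $f_l$ live below distinct nodes
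$$(X_1^0,\dots,X^0_{a_l-1},Z_l),\qquad Z_l\ne X^0_{a_l},\qquad a_1\le a_2\le\dots\le a_0.$$
Any $k$ of the triples $(a_l,Z_l,X^0_{a_l})$ form a configuration. Apply the shear at $\nu_0$ to all the functions.

Fix $\lambda>1$, and let $A$ be the set where $|f_0|$ and all the $|f_l|$ exceed $\lambda$. We may assume that $A$ is nonempty. Write its measure as $e^{-\tau}$, and put $\ell=2\log\lambda$. We will prove
\begin{equation}\label{goal}
\tfrac12p_1\ell\le\tau+C.
\end{equation}
This says that $A$ has measure $O(\lambda^{-p_1})$, which suffices because $p_1>p$.

\emph{Step 2: choosing $k$ branches.} Let $(y,b)$ be uniformly distributed on $A$. For $0\le a\le m$ put
$$Y(a)=\sum_{j=1}^J\cD(y_j\mid y_{>j},b_{>a+j}).$$
Reveal the variables in the order $\dots,b_{a+j+1},y_j,b_{a+j},y_{j-1},\dots$, skipping indices that are out of range. The chain rule gives
\begin{equation}\label{chain}
\sum_{i=1}^{J+m}\cD(b_i\mid b_{>i},y_{\ge i-a})=\tau-Y(a).
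\end{equation}
The function $Y$ is nonincreasing and takes values in $[0,\tau]$. Divide the indices $l\ge1$ into $\lceil1/\eta\rceil$ consecutive groups of size $k$. In one group, the least and greatest values $a^-$ and $a^+$ of $a_l$ satisfy
\begin{equation}\label{run}
Y(a^-)\le Y(a^+)+\eta\tau.
\end{equation}
Renumber this group as $l=1,\dots,k$, and let $\Delta_{l,i}$ be the matrices of its configuration. Put $V_{l,i}=\ker\Delta_{l,i}$ if $\beta<1$, and $V_{l,i}=\im\Delta_{l,i}$ if $\beta>1$. Choose $U_i$ to maximize
$$\sum_{l=1}^k\dim(V_{l,i}\cap U)-k\theta\dim U.$$
The maximum is nonnegative, and $\dim\Delta_{l,i}[U]\ge\dim(V_{l,i}\cap U)$. So $U_i$ is exceptional at $i$, and genericity gives
\begin{equation}\label{few}
\sum_{l,i}\dim\Delta_{l,i}[U_i]<t.
\end{equation}
By Lemma \ref{BL} with $c_l=1/(k\theta)$, for any $z$ and $\cP$,
\begin{equation}\label{average}
\frac1k\sum_{l=1}^k\cD_{V_{l,i}/U_i}(z\mid\cP)\le\theta\,\cD(z\mid\cP).
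\end{equation}

\emph{Step 3: one digit at a time.} Fix $0\le l\le k$ and write $f_l=\sum_xc_x\chi(\Theta_x)$. Let $w_j$ be the Haar average of $|f_l|^2$ in the variables $y_1,\dots,y_{j-1}$. Thus
$$w_j=\sum_{x_{<j}=x'_{<j}}c_x\overline{c_{x'}}\,\chi(\Theta_x-\Theta_{x'}).$$
We have $w_{a_lP+1}=|f_l|^2$ and $w_{J+1}\le1$, and every $w_j$ is positive on $A$. Hence, with expectations over $A$,
\begin{equation}\label{telescope}
\ell\le\sum_{a_lP<j\le J}\E\log\frac{w_j}{w_{j+1}}.
\end{equation}

Fix $j$ in this range. Put $i=j$ if $\beta<1$ and $i=a_l+j$ if $\beta>1$. Let $\Delta=\Delta_{l,i}$ if $l\ge1$, and $\Delta=0$ if $l=0$. Set
$$z=y_j+\Delta^{\mathsf T}b_{a_l+j},\qquad\cP=(y_{>j},b_{>a_l+j}).$$
We claim that $w_j$ depends only on $z$ and $\cP$. Consider the sheared phase $\Theta_x-\Theta_{x'}$, where $x,x'$ occur in $f_l$ and $x_{<j}=x'_{<j}$. The terms of \eqref{phase} belonging to digits $j'<j$ cancel, and those with $a<a_l$ vanish by the shear. Every other term involving $b$ has index $a+j'$ with $a\ge a_l$ and $j'\ge j$; for the terms containing $\psi$ we have $a=a(j')>a_l$. The index $a_l+j$ therefore occurs only for $(a,j')=(a_l,j)$. So the phase is $(x_j-x_j')\cdot z$ plus a function of $\cP$, as claimed.

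For fixed $\cP$, the function $u(z)=w_j/w_{j+1}$ has mean one and is a sum of squared moduli of polynomials with spectrum in $D$. Let $W\subset\F^r$ be a subspace of dimension at most $t$. Averaging over a coset of $W^\perp$ removes the cross terms between different cosets of $W$. By Cauchy--Schwarz and ii), every such average of $u$ is at most $B_W$, where $B_0=1$ and $B_W=B$ for $W\ne0$. Jensen's inequality, applied conditionally on $(z_W,\cP)$, gives
\begin{equation}\label{gibbs}
\E\log\frac{w_j}{w_{j+1}}\le\log B_W+(r-\dim W)\log q-H(z\mid z_W,\cP).
\end{equation}
For $l=0$ take $W=0$. Then \eqref{telescope} yields
\begin{equation}\label{reference}
\ell\le Y(a_0)\le Y(a^+).
\end{equation}
For $l\ge1$ take $W=\Delta[U_i]$. By \eqref{few}, the terms $\log B_W$ contribute at most $t\log B$ to \eqref{telescope}. To bound the other terms, write $U=U_i$ and $V=V_{l,i}$.

\emph{Step 4: the case $\beta<1$.} Here $V=\ker\Delta$ and $W=U\cap V$, so $z_V=(y_j)_V$. Given $y_j$, knowing $z$ is the same as knowing $(b_{a_l+j})_{\im\Delta}$. Therefore
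\begin{align*}
H(z\mid z_W,\cP)&=H(z_V\mid z_W,\cP)+H(z\mid z_V,\cP)\\
&\ge H\big((y_j)_V\mid(y_j)_U,\cP\big)+H\big((b_{a_l+j})_{\im\Delta}\mid y_j,\cP\big).
\end{align*}
Also $r-\dim W=\dim((V+U)/U)+\operatorname{rank}\Delta$. So the right side of \eqref{gibbs} is at most
$$\log B_W+\cD_{V/U}(y_j\mid y_{>j},b_{>a^-+j})+\cD(b_{a_l+j}\mid y_{\ge j},b_{>a_l+j}),$$
where we have added information in the middle term. Sum over $j$ and average over $1\le l\le k$. The middle terms contribute at most $\theta Y(a^-)$, by \eqref{average}. The last terms contribute at most $\tau-Y(a^+)$, by \eqref{chain} and the monotonicity of $Y$. Using \eqref{run} and \eqref{reference}, we get
$$\ell\le\theta Y(a^-)+\tau-Y(a^+)+t\log B\le(1+\eta)\tau-(1-\theta)\ell+t\log B.$$
By \eqref{theta}, this is \eqref{goal}.

\emph{Step 5: the case $\beta>1$.} Here $i=a_l+j$, $V=\im\Delta$ and $W=\Delta^{-1}(U)$. The variable $z_W$ is determined by $y_j$ and $(b_i)_U$, so
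$$H(z\mid z_W,\cP)\ge H\big((b_i)_V\mid(b_i)_U,y_j,\cP\big).$$
Also $r-\dim W=\dim((V+U)/U)$. So the right side of \eqref{gibbs} is at most
$$\log B_W+\cD_{V/U}(b_i\mid b_{>i},y_{\ge i-a^+}).$$
Sum over $j$ and average over $l$. By \eqref{average}, \eqref{chain} and \eqref{reference},
$$\ell\le\theta\big(\tau-Y(a^+)\big)+t\log B\le\theta(\tau-\ell)+t\log B.$$
This is again \eqref{goal}.
\end{proof}

\subsection{From the multilinear estimate to the linear one}
We work under the hypotheses of Theorem \ref{core}. Put $K=K_p(S)$, which is finite because $S$ is finite. Constants $C$ may depend on $p$, $K_1$ and the fixed parameters, and any further dependence is shown by a subscript. All functions called $f$ or $g_i$ have spectrum in $S$.

\begin{lemma}\label{quantile}
Let $g_i$ be finitely many nonzero functions with $m_i=\|g_i\|_2^2\le\delta$ and $\sum m_i\le1$. Put $v_i=|g_i|/\sqrt{m_i}$. Suppose that $\|\min_{i\in I}v_i\|_p\le M$ whenever $|I|=\kappa$. Then
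$$\Big\|\Big(\sum_i|g_i|^2\Big)^{1/2}\Big\|_p\le(2\kappa\delta)^\gamma K+\delta^{-\kappa/p}M.$$
\end{lemma}

\begin{proof}
At each point, order the indices by decreasing $v_i$. Let $I$ be the shortest initial segment with $\sum_Im_i\ge\kappa\delta$, and let $v_*=\min_Iv_i$. If there is no such segment, let $I$ contain all the indices and put $v_*=0$. In both cases $\sum_Im_i\le2\kappa\delta$, so H\"older's inequality gives
$$\Big(\sum_im_iv_i^2\Big)^{1/2}\le(2\kappa\delta)^\gamma\Big(\sum_im_iv_i^p\Big)^{1/p}+v_*.$$
The first term has $L^p$ norm at most $(2\kappa\delta)^\gamma K$. If $v_*>0$, then removing fewer than $\kappa$ indices from $I$ leaves mass at least $\delta$. Hence
$$\delta^\kappa v_*^p\le\sum_{i_1,\dots,i_\kappa\text{ distinct}}m_{i_1}\cdots m_{i_\kappa}\min_lv_{i_l}^p,$$
and the right side has integral at most $M^p$.
\end{proof}

\begin{lemma}\label{wide}
Let $f$ live below a node $\nu$ that is not a leaf, with $\|f\|_2\le1$. If every child of $\nu$ has mass at most $\delta$, then
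$$\|f\|_p\le C\delta^\gamma K+C_\delta.$$
\end{lemma}

\begin{proof}
Let $a$ be the depth of $\nu$, and apply the shear at $\nu$. For words extending $\nu$, the matrix terms that remain in \eqref{phase} involve only the $b_i$ with $i>(a+1)(P+1)$. The map $j\mapsto a(j)+j$ is injective. So the variables $(y_j,b_{a+1+j})$ with $a(j)=a+1$ occur only through
$$\sum_{a(j)=a+1}\big(x_j\cdot y_j+\psi(x_j)\cdot b_{a+1+j}\big).$$
Fix all the other variables. Then $f$ is a polynomial with spectrum in $(\operatorname{graph}\psi)^P$, whose coefficients have moduli $|f_\mu|$, where $\mu$ runs over the children of $\nu$. Apply \eqref{product} and integrate in the other variables to get
$$\|f\|_p\le K_1^P\Big\|\Big(\sum_\mu|f_\mu|^2\Big)^{1/2}\Big\|_p.$$
Now use Lemma \ref{quantile}, with $M=C$ by Theorem \ref{multilinear}.
\end{proof}

A node \emph{hangs from} a downward path if its parent is on the path and it is not. Nodes hanging from one path are pairwise incomparable.

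\begin{lemma}\label{path}
Let $\|f\|_2\le1$ and $f=\sum_\mu f_\mu$, where the nodes $\mu$ hang from a single path starting at the root. If each $\mu$ has mass at most $\delta$, then
$$\|f\|_p\le C\delta^{\gamma/2}K+C_\delta.$$
\end{lemma}

\begin{proof}
Let $\nu_a$ be the node of depth $a$ on the path, and let $F_a$ be the sum of the $f_\mu$ with parent $\nu_a$. Choose a word $x^0$ extending the last node of the path. The average of $\chi(-x^0\cdot y)f$ in $y_1,\dots,y_{aP}$ is $\chi(-x^0\cdot y)f_{\nu_a}$. So after this modulation the $F_a$, in reverse order, are martingale differences. Burkholder's inequality \cite{Bu} gives
$$\|f\|_p\le C\Big\|\Big(\sum_a|F_a|^2\Big)^{1/2}\Big\|_p.$$

If $\|F_a\|_2^2>\sqrt\delta$, Lemma \ref{wide} gives $\|F_a\|_p\le(C\delta^{\gamma/2}K+C_\delta)\|F_a\|_2$. By Minkowski's inequality, the square function of these terms satisfies the required bound.

Now take any $\kappa$ of the other nonzero $F_a$, and normalize each in $L^2$. Let $\rho>0$. Split each one into at most $1/\rho$ parts living below single hanging nodes, and a remainder in which all children have mass at most $\rho$. The minimum of the $\kappa$ moduli is at most the sum of the moduli of the remainders, plus the sum of at most $\rho^{-\kappa}$ minima to which Theorem \ref{multilinear} applies. By Lemma \ref{wide}, its $L^p$ norm is at most $C\rho^\gamma K+C_\rho$. Lemma \ref{quantile} therefore bounds the square function of these $F_a$ by
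$$C\delta^{\gamma/2}K+\delta^{-\kappa/(2p)}(C\rho^\gamma K+C_\rho).$$
Choose $\rho$ so that $\delta^{-\kappa/(2p)}\rho^\gamma=\delta^{\gamma/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Let $\|f\|_2=1$ and $0<\rho<\delta<1$. Call a node \emph{heavy} if its mass exceeds $\delta$. The heavy nodes form a rooted tree with at most $1/\delta$ terminal nodes, so they are covered by at most $1/\delta$ paths of heavy nodes starting at the root. Every word either is a heavy leaf or extends exactly one non-heavy child of a heavy node. Accordingly, write
$$f=f^{(0)}+f^{(1)}+f^{(2)}.$$
Here $f^{(0)}$ comes from the heavy leaves, $f^{(1)}$ from the children with mass in $(\rho,\delta]$, and $f^{(2)}$ from the children with mass at most $\rho$.

The first part has at most $1/\delta$ terms, so $\|f^{(0)}\|_\infty\le\delta^{-1/2}$.

The second part is a sum of at most $1/\rho$ functions $f_\mu$, with the $\mu$ pairwise incomparable. Separating the $\kappa$ largest terms at each point gives
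$$|f^{(1)}|\le\kappa\Big(\sum_\mu|f_\mu|^p\Big)^{1/p}+\frac1\rho\sum_{|I|=\kappa}\min_{\mu\in I}|f_\mu|.$$
Since $\sum_\mu\|f_\mu\|_p^p\le K^p\delta^{p/2-1}$, Theorem \ref{multilinear} shows that $\|f^{(1)}\|_p\le\kappa\delta^\gamma K+C_\rho$.

For the third part, assign each child to one of the paths through its parent, and apply Lemma \ref{path} to each path. Adding the three bounds and taking the supremum over $f$, we obtain
$$K\le\big(\kappa\delta^\gamma+C\delta^{-1}\rho^{\gamma/2}\big)K+C_{\delta,\rho}.$$
Choose first $\delta$ and then $\rho$ so that the coefficient of $K$ is at most $1/2$.
\end{proof}

\subsection{Finding the ingredients}

\begin{proof}[Proof of Proposition \ref{ingredients}]
The values of a random polynomial of degree less than $u$ over an extension of $\F$ are uniform and $u$-wise independent. So, for fixed $u$, a family of $q^{O(1)}$ uniform, $u$-wise independent vectors of fixed length can be generated from a sample space of size $q^{O(1)}$. We show that such spaces contain the required objects. Each condition involves only $q^{O(1)}$ configurations and subspaces, so the objects can be found by search. To test genericity for a given configuration, one maximizes $e_i(U)$ over exceptional $U$ separately for each $i$.

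\emph{The table.} Choose the matrices $L_{a,i}(X)$ uniformly and $2kt$-wise independently, and fix a configuration. For any $t$ or fewer values of $i$, the matrices $\Delta_{l,i}$ are then independent and uniform, because each involves a table entry that the others do not.

Put $R=\max(r,s)$. Let $c=s$ if $\beta<1$ and $c=s-r$ if $\beta>1$, so that $c-(1-\theta)R=\eta R$ in both cases. A space of dimension $w$ has at most $4q^{e(w-e)}$ subspaces of dimension $e$. We take a union bound over the subspaces of $U$ if $\beta<1$, and over those of $\F^r$ if $\beta>1$. For uniform $\Delta$ and $\dim U=w$, this gives
$$\mathbb P(\dim\Delta[U]\ge e)\le4q^{-e(e+c-w)}.$$
Suppose that nonnegative integers $d_1,\dots,d_k$ have sum $e\ge k\theta w$. Then
$$\sum_ld_l(d_l+c-w)\ge e(e/k+c-w)\ge e\big(c-(1-\theta)R\big)=\eta Re.$$
For a given $e\ge1$ there are at most $k^e$ choices of the $d_l$. Since $\theta\ge\eta$, there are at most $q^{Re/(k\eta)}\le q^{\eta Re/2}$ subspaces $U$ with $k\theta\dim U\le e$. So the probability that some $U$ exceptional at $i$ has $e_i(U)=e$ is at most
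$$4^kk^eq^{-\eta Re/2}\le q^{-\eta Re/3}.$$

If genericity fails for this configuration, then there are at most $t$ indices $i$ for which the values $e_i(U_i)$ are positive and have total $e\ge t$. For a given $e$, these indices and values can be chosen in at most $(J+m)^e\le q^e$ ways. Since $R>t\ge12/\eta$, the probability of failure is at most
$$\sum_{e\ge t}q^{e-\eta Re/3}\le2q^{-\eta Rt/4}\le2q^{-4PRk}.$$
There are at most $(mq^{2Pr})^k\le q^{3PRk}$ configurations, so some table in the sample space is generic.

\emph{The digits.} We may assume $|T|=q^r$. Apply a random invertible linear map to $T$, and project to the first $r$ coordinates. Each pair of points collides with probability at most $q^{-r}$. So for some map there are at most $q^r/2$ colliding pairs, and the projection $D_0$ has at least $q^r/2$ elements. Choosing one point above each element of $D_0$ defines $\psi$, and its graph has constant at most $K_p(T)$.

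Next colour $\F^r$ uniformly and $B$-wise independently with $q^{t+1}$ colours; this way of obtaining subspace-evasive sets is in the spirit of \cite{G}. The probability that some affine subspace of dimension $t$ contains $B$ points of one colour is at most
$$q^{r(t+1)}\,q^{tB}\,q^{-(t+1)(B-1)}=q^{-1}.$$
Fix a colouring for which this does not happen, and let $D$ be the largest colour class in $D_0$.
\end{proof}

\subsection{Passing to the integers}

\begin{lemma}\label{transfer}
Let $S\subset\F^n$, identified with a subset of $\{0,\dots,q-1\}^n$, and let $Q\ge nq$ be an integer. Then
$$\widetilde S=\Big\{\sum_{i=1}^n\xi_iQ^{i-1}:\xi\in S\Big\}\subset\Z$$
satisfies $K_p(\widetilde S)\le e^{2\pi}K_p(S)$. Also, reducing a subset of $\{0,\dots,N-1\}$ modulo $N$ multiplies its constant by at most $e^{2\pi}$.
\end{lemma}

\begin{proof}
Let $g$ be a polynomial on $\mathbb T=\mathbb R/\Z$ with frequencies in $[0,q)$. Bounding the error in a Riemann sum by the total variation, and using Bernstein's inequality $\|g'\|_p\le2\pi q\|g\|_p$, we get
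\begin{equation}\label{MZ}
\frac1Q\sum_{u=0}^{Q-1}|g(\omega+u/Q)|^p\le\|g\|_p^p+\frac pQ\|g\|_p^{p-1}\|g'\|_p\le e^{2\pi pq/Q}\|g\|_p^p.
\end{equation}
This holds for all positive integers $q,Q$. Taking $q=Q=N$ and $\omega=0$ proves the second assertion.

Let $F$ be a polynomial on $\mathbb T^n$ with spectrum in $S$. Averaging over the cosets of $(q^{-1}\Z/\Z)^n$ shows that $\|F\|_p\le K_p(S)\|F\|_2$. In the integral
$$\int_{\mathbb T}|F(\omega,Q\omega,\dots,Q^{n-1}\omega)|^p\,d\omega,$$
replacing $\omega$ by $\omega+u/Q$ changes only the first argument. By \eqref{MZ}, we can make that argument an independent variable at the cost of a factor $e^{2\pi p/n}$. Substitute $\omega$ for $Q\omega$ and repeat. The integral is thus at most $e^{2\pi p}\|F\|_p^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After increasing $p$ slightly and decreasing $\epsilon$, we may assume that both are rational and that $\epsilon<2/p$. We may also assume that $N$ is large, since for bounded $N$ the whole interval will do.

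\emph{The lifting step.} Let $0<\sigma'<\sigma<2/p$. Choose a rational $\beta\ne1$ with $\sigma'<1/(1+\beta)<\sigma$; then $p<2(1+\beta)$. In Subsection \ref{construction}, take $P$ large, then $r$ large, and then an integer $A$ large, so that
\begin{equation}\label{rate}
\frac{P(r-t-2)}{(Pr+(P+1)s)(1+1/A)}>\sigma'.
\end{equation}
This is possible because $t$ does not depend on $r$. Let $q$ be the least prime that is at least $\lceil\log_2N\rceil^A$. Suppose that we are given $T_0\subset\Z_q$ with $|T_0|\ge q^\sigma$ and $K_p(T_0)\le K_0$.

Put $Q=q\lceil\log_2N\rceil\le q^{1+1/A}$. Let $m$ be the largest integer for which $Q^n\le N$, with $n$ as in \eqref{defS}. Then $J+m\le n\le Q/q\le q$. The set $T=T_0^{r+s}$ has at least $q^r$ elements, and $K_p(T)\le K_0^{r+s}$. Proposition \ref{ingredients}, Theorem \ref{core} and Lemma \ref{transfer} now give a set $\widetilde S\subset\{0,\dots,N-1\}$. Its constants in $\Z$ and in $\Z_N$ are bounded in terms of $p,\sigma,\sigma'$ and $K_0$. Moreover,
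$$|\widetilde S|\ge q^{mP(r-t-2)},\qquad N<Q^{n(1+1/m)},$$
and $m\to\infty$ with $N$. So \eqref{rate} gives $|\widetilde S|\ge N^{\sigma'}$ for large $N$.

Given $T_0$, the table, $D$ and $\psi$ are found in time $q^{O(1)}=(\log N)^{O(1)}$. The elements of $\widetilde S$ are indexed by $D^J$ and computed from \eqref{phase}. To test membership, read $x$ from the base $Q$ expansion and recompute the remaining coordinates. Each of these operations takes time $(\log N)^{O(1)}$.

\emph{Iteration.} Fix rationals $2/p>\sigma_0>\sigma_1>\sigma_2>\sigma_3=2/p-\epsilon$. Put $N_3=N$, and let $N_{j-1}$ be the prime required by the lifting step for $N_j$ with $(\sigma,\sigma')=(\sigma_{j-1},\sigma_j)$. Then $N_0=(\log\log\log N)^{O(1)}$.

For each subset of $\Z_{N_0}$ of size $\lceil N_0^{\sigma_0}\rceil$, estimate $K_p$ to within a factor of $4$ by testing a $\frac12$-net of the unit sphere of coefficients. Choose a subset with the least estimate. By Theorem \ref{bourgain}, its constant is bounded in terms of $p$. The search takes time $\exp(N_0^{O(1)})=O(\log N)$.

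Now apply the lifting step three times. The first two resulting sets lie in $\Z_{N_1}$ and $\Z_{N_2}$, and can be listed in full in time $(\log N)^{O(1)}$. The third is the required set $S_N$.
\end{proof}

\end{document}
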